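\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[top=3cm,bottom=3cm,left=2.3cm,right=2.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\vv}{\mathrm v}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\PSH}{PSH}
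\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The left tail of the quantum Mabuchi energy\\ on K\"ahler manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lacoin, Rhodes and Vargas built a path integral for the Mabuchi K-energy on Riemann surfaces, in the $L^4$ phase of Gaussian multiplicative chaos. We construct such an integral on compact K\"ahler manifolds of every dimension, in the whole subcritical phase. We show that the chaos is the Monge--Amp\`ere measure of a H\"older potential, however small its Hausdorff dimension. Its renormalised K-energy has all negative exponential moments whenever the classical K-energy is bounded below, and this conclusion fails on the blow-up of the projective plane. If the K\"ahler class contains a unique metric of constant scalar curvature, the left tail decays doubly exponentially and the random metrics converge to that metric in the classical limit.
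\end{abstract}

\section{Introduction}

Gaussian multiplicative chaos (GMC) is the exponential of a log-correlated Gaussian field \cite{Kah}. On a Riemann surface it serves as the area form of a random metric. Following a proposal of Ferrari, Klevtsov and Zelditch \cite{FKZ12}, Lacoin, Rhodes and Vargas \cite{LRV} weighted this metric by its Mabuchi K-energy. The entropy term of the K-energy becomes a derivative martingale, whose left tail decides whether the path integral converges. They controlled this tail in the $L^4$ phase. For the Gaussian branching random walk, Bonnefont and Vargas \cite{BV} found its sharp order in the same phase, and Chen, Huang and Ma \cite{CHM} then covered all subcritical parameters.

The K-energy is defined in every complex dimension $n$, and its critical points are the constant scalar curvature K\"ahler (cscK) metrics. The programme of \cite{FKZ13} is to integrate over K\"ahler metrics in this generality, whereas the approach of \cite{LRV} is, as its authors point out, confined to $n=1$. Two obstacles appear when $n\ge2$. The metric must be recovered from its volume form through a nonlinear Monge--Amp\`ere equation, here with a fractal right-hand side. Moreover, the classical K-energy need not be bounded below, so that a tail estimate has to take the stability of the manifold into account. This paper deals with both obstacles. Earlier models of random K\"ahler metrics in higher dimension use finite-dimensional spaces of Bergman metrics \cite{FKZ13} or point processes \cite{Ber}. GMC on even-dimensional manifolds has been studied in the setting of conformal geometry \cite{DHKS,GKS}.

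\medskip
Let $(\X,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$. Put $d=2n$, $V=\int\omega^n$ and $\vv=\omega^n/V$, and write $\nu(f)=\int f\,\dd\nu$. Let $\PSH$ be the set of $\omega$-plurisubharmonic ($\omega$-psh) functions; see \cite{GZ} for the standard facts about them. For bounded $\phi\in\PSH$, set $\omega_\phi=\omega+\ddc\phi$, where $\ddc=i\partial\bar\partial$, and $\MA(\phi)=\omega_\phi^n/V$. The probability measure $\nu=\MA(\phi)$ determines $\phi$ up to a constant. By Yau's theorem \cite{Yau}, the K\"ahler metrics of the class $[\omega]$ correspond in this way to the smooth positive volume forms of mass one. The K-energy is given by the Chen--Tian formula \cite{Chen}
\[
\cM(\nu)=\Ent(\nu)+\cE(\nu),
\]
where $\Ent$ is the entropy relative to $\vv$ and, with $\bar S=\frac nV\int\Ric(\omega)\wedge\omega^{n-1}$,
\[
\cE(\nu)=\bar S\,E(\phi)-\frac1V\sum_{k=0}^{n-1}\int\phi\,\Ric(\omega)\wedge\omega_\phi^k\wedge\omega^{n-1-k},
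\qquad
E(\phi)=\frac1{(n+1)V}\sum_{k=0}^n\int\phi\,\omega_\phi^k\wedge\omega^{n-k}.
\]
We call $[\omega]$ \emph{semistable} if $\cM+\ep\Ent$ is bounded below on smooth volume forms for every $\ep>0$. We call it \emph{stable} if $\cM-\ep\Ent$ is bounded below for some $\ep>0$. These are analytic forms of K-semistability and uniform K-stability. A cscK metric minimises $\cM$ \cite{BB}, so its class is semistable. A class is stable if and only if it contains exactly one cscK metric.\footnote{Stability is the usual coercivity with respect to Aubin's functional $J$, since $J\le C(1+\Ent)$ and $|\cE|\le C(1+J)$. It implies existence \cite{CC}. When cscK metrics exist, they form one orbit of $\mathrm{Aut}_0(\X)$ \cite{BB}, which is a point or is unbounded \cite{DR}, and $\cM$ is coercive modulo this group \cite{BDL20}.} Examples are all K\"ahler classes on Calabi--Yau manifolds, and the canonical class when it is ample.

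We consider log-correlated fields $X=\sum_{j\ge0}Y_j$. The $(Y_j)_{j\ge1}$ are independent continuous centred Gaussian fields such that
\begin{equation}\label{field}
\begin{gathered}
\E[Y_j(x)^2]=\log2,\qquad \E[(Y_j(x)-Y_j(y))^2]\le C_02^j\dist(x,y),\\
\E[Y_j(x)Y_j(y)]=0\quad\text{if }\dist(x,y)\ge C_02^{-j}.
\end{gathered}
\end{equation}
The Gaussian field $Y_0$ is $\alpha$-H\"older for some $\alpha\in(0,1/2)$, and may depend on the others. The main example is the \emph{polyharmonic field}, whose covariance is a multiple of $(-\Delta)^{-n}$; we always decompose it as in Lemma \ref{poly}. For $n=1$ it is the Gaussian free field.

Throughout, $\gamma\in(0,\sqrt{2d})$, which is the whole subcritical phase. With $X_j=Y_0+\dots+Y_j$ and $t_j=j\log2$, define
\[
W_j=\vv\big(e^{\gamma X_j-\gamma^2t_j/2}\big),\qquad D_j=\partial_\gamma W_j,\qquad \mu_j=W_j^{-1}e^{\gamma X_j-\gamma^2t_j/2}\,\vv .
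\]
The entropy is tied to the derivative martingale by the identity
\[
\cH_j:=\Ent(\mu_j)-\frac{\gamma^2}2t_j=\gamma\frac{D_j}{W_j}-\log W_j .
\]
Almost surely, $W_j$, $D_j$, $\cH_j$ and $\mu_j$ converge to limits $W>0$, $D$, $\cH$ and $\mu$, as Section \ref{sec:MA} shows along the way. Thus $\mu$ is the GMC measure normalised to have mass one.

\subsection{Results}

The first result turns $\mu$ into a random singular K\"ahler metric.

\begin{thm}\label{CY}
Almost surely there is a H\"older continuous $\phi\in\PSH$, unique up to a constant, such that $\MA(\phi)=\mu$. In particular, $\mu$ charges no pluripolar set. Moreover $\cE(\mu_j)\to\cE(\mu)$ almost surely.
\end{thm}

The measure $\mu$ has dimension $2n-\gamma^2/2$, which tends to $0$ at the critical point. The known sufficient condition $\mu(B(x,r))\le Cr^{2n-2+\ep}$ of \cite{Hiep} therefore cannot give this result.

We can now define the \emph{quantum K-energy} and its partition function:
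\[
\cK=\theta\,\cH+\cE(\mu),\qquad \theta=\frac1{1-\gamma^2/(2d)},\qquad \cZ(\gamma,\beta)=\E\big[e^{-\beta\cK}\big].
\]
When $\cZ$ is finite, the path integral is the probability measure $\P_{\gamma,\beta}=\cZ^{-1}e^{-\beta\cK}\,\P$. Our main result is the following.

\begin{thm}\label{upper}
Let $n\ge1$ and $\gamma\in(0,\sqrt{2d})$.
\begin{enumerate}
\item For every K\"ahler class, $\cZ(\gamma,\beta)<\infty$ when $\beta>0$ is small enough.
\item If $[\omega]$ is semistable, then $\cZ(\gamma,\beta)<\infty$ for all $\beta>0$.
\item If $[\omega]$ is stable, there are $c,C>0$ such that $\P(\cK<-x)\le C\exp(-ce^{cx})$ for $x\ge0$.
\end{enumerate}
The bound in \textup{(iii)} holds for $\cH$ with no assumption on the class.
\end{thm}

Neither the constant $\theta$ nor the hypothesis in (ii) can be dispensed with.

\begin{thm}\label{lower}
Let $X$ be the polyharmonic field and $\gamma\in(0,\sqrt{2d})$. In both cases below, let $\omega\in2\pi c_1(\X)$ be torus invariant.
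\begin{enumerate}
\item If $\X=\mathbb{CP}^n$ and $0<\theta'<\theta$, then $\E[e^{-\beta(\theta'\cH+\cE(\mu))}]=\infty$ for large $\beta$.
\item If $\X$ is the blow-up of $\mathbb{CP}^2$ at a point, then $\cZ(\gamma,\beta)=\infty$ for large $\beta$.
\end{enumerate}
\end{thm}

Finally, the path integral recovers the cscK metric and detects its existence. We measure convergence by Aubin's functional $I(\phi,\psi)=\int(\phi-\psi)(\MA(\psi)-\MA(\phi))$. Convergence for $I$ implies weak convergence of the currents and of their volume forms \cite{BBEGZ}.

\begin{thm}\label{classical}
Let $X$ be the polyharmonic field. Let $\gamma\to0$, with $\beta=\beta(\gamma)$ such that $\gamma^2\beta\to\infty$ and $\gamma^2\log\beta\to0$.
\begin{enumerate}
\item If $[\omega]$ contains a unique cscK metric $\omega_{\phi_*}$, then $-\beta^{-1}\log\cZ(\gamma,\beta)\to\min\cM$, and $\P_{\gamma,\beta}(I(\phi,\phi_*)>\zeta)\to0$ for every $\zeta>0$.
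\item The class contains a unique cscK metric if and only if, for some $s>1$,
\[
\limsup\ \beta^{-1}\log\E\big[e^{-\beta(\theta\cH+s\cE(\mu))}\big]<\infty .
\]
\end{enumerate}
\end{thm}

\begin{rem}
For $n=1$, $\theta=(1-\gamma^2/4)^{-1}$ is the quantum correction found in \cite{LRV}, and $2\cK$ is their action at unit area. The different normalisation of the chaos only adds a deterministic H\"older function to $Y_0$ and a bounded term to $\cK$. In genus at least one, the fixed-area Liouville measure has a density with all moments with respect to the free field. Theorem \ref{upper} thus extends their fixed-area path integral from $\gamma<1$ to $\gamma<2$. In every dimension it also shows that $\gamma D/W=\cH+\log W$ has all negative exponential moments, which is proved in \cite{CHM} for the branching random walk.
\end{rem}

\begin{rem}
For $n\ge2$ the Gaussian reference measure depends on $\omega$, and we make no claim of background independence. We do not determine the best constants in Theorem \ref{upper}(iii).
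\end{rem}

\section{The Monge--Amp\`ere equation: proof of Theorem \ref{CY}}\label{sec:MA}

\subsection{Heuristics}

We must show that $\mu$ gives little mass to the set where a psh function oscillates at scale $r$. This set has small volume, which would suffice for one fixed function. However, the function may be chosen after the chaos is revealed, and the set may have a larger dimension than $\mu$. The way out is that there are very few such sets. Up to a precision that is a power of $r$, there are only $\exp(r^{-\kappa})$ psh functions at scale $r$, with $\kappa$ as small as we like. A maximal inequality then controls all of them at once.

\subsection{Oscillations of plurisubharmonic functions}

Let $B_R$ be the ball of radius $R$ centred at $0\in\mathbb C^n$. Let $\cU_A$ be the set of psh functions $w\le0$ on $B_6$ with $\max_{\bar B_1}w\ge-A$. Put $w^r(x)=\max_{\bar B(x,r)}w$. This is a convex nondecreasing function of $\log r$, and $-A\le w^2\le w^4\le0$ on $B_1$. Hence
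\begin{equation}\label{convex}
0\le w^{r'}(x)-w^r(x)\le A\log_2(r'/r),\qquad x\in B_1,\quad 0<r\le r'\le2 .
\end{equation}
The next lemma combines Demailly's approximation theorem with the classical count of bounded holomorphic functions \cite{KT}.

\begin{lem}\label{net}
Let $\kappa\in(0,1)$ and $\kappa'=\kappa/(2d+4)$. There is $C=C(A,n,\kappa)$ such that for $r\le1/3$:
\begin{enumerate}
\item $\int_{B_1}(w^{3r}-w^r)\,\dd x\le C\sqrt r$ for all $w\in\cU_A$;
\item $\cU_A$ splits into at most $\exp(Cr^{-\kappa})$ classes, and any $w,\tilde w$ in the same class satisfy $|w^\rho-\tilde w^\rho|\le Cr^{\kappa'}$ on $B_1$ for $\rho\in\{r,3r\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The submean inequality bounds $\cU_A$ in $L^1(B_3)$. For $x\in B_2$, let $\bar w(x)$ be the mean of $w$ on $B(x,\sqrt r)$. If $|y-x|\le3r$, this ball lies in $B(y,\sqrt r+3r)$. As $w\le0$, we get $w(y)\le(1+3\sqrt r)^{-d}\bar w(x)$. Therefore
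\[
0\le w^{3r}-w^r\le \bar w-w+C\sqrt r\,|\bar w|\quad\text{on }B_2 .
\]
Integrate against a smooth cutoff $\chi\ge0$ supported in $B_2$ and equal to $1$ on $B_1$. Since $\int\chi(\bar w-w)=\int w(\bar\chi-\chi)=O(\sqrt r)$, the claim follows.

(ii) Let $m=\lceil r^{-\kappa/(d+2)}\rceil$. Let $(g_l)$ be an orthonormal basis of the holomorphic functions in $L^2(B_6,e^{-2mw})$, and put $\Pi=\sum|g_l|^2$. By \cite[Proposition 3.1]{Dem}, with $C$ independent of $m$ and $w$,
\[
C^{-1}e^{2mw(z)}\le\Pi(z)\le Cs^{-d}e^{2mw^s(z)},\qquad 0<s<6-|z| .
\]
Take $s=\rho/m$, maximise over $\bar B(x,\rho)$ and use \eqref{convex}. On $B_1$ we obtain
\begin{equation}\label{berg}
\Big|\frac1{2m}\log\Pi^\rho-w^\rho\Big|\le C\,\frac{\log(m/r)}m\le Cr^{\kappa'},\qquad \Pi^\rho\ge e^{-\ell},\quad \ell:=Cm\log(1/r),
\end{equation}
where $\Pi^\rho(x)=\max_{\bar B(x,\rho)}\Pi$.

The function $\sum g_l(z)\overline{g_l(\bar z')}$ is holomorphic on $B_5\times B_5$, is bounded there by $C$ by Cauchy--Schwarz, and equals $\Pi(z)$ at $z'=\bar z$. Its homogeneous part of degree $k$ is thus at most $C(2/5)^k$ on $\bar B_2\times\bar B_2$. So on $\bar B_2$, $\Pi$ is within $e^{-\ell}/4$ of a polynomial in $(z,\bar z)$ of degree at most $C\ell$. These polynomials lie in a ball of radius $C$ in a normed space of dimension at most $C\ell^d$. By a volume argument, the functions $\Pi$ fall into at most $\exp(C\ell^{d+1})\le\exp(Cr^{-\kappa})$ classes of diameter at most $e^{-\ell}$ in the supremum norm on $\bar B_2$. Within a class the functions $\Pi^\rho$ agree up to a factor $2$, and \eqref{berg} concludes.
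\end{proof}

We now put a tree structure on $\X$. Using a smooth triangulation, cut $\X$ into finitely many bi-Lipschitz images of $[0,1]^d$. Let $\cD_0=\{\X\}$, let $\cD_1$ consist of these pieces, and obtain $\cD_2,\cD_3,\dots$ by dyadic subdivision. Boundaries are assigned so that the $\cD_j$ are nested Borel partitions. A \emph{cube} $Q\in\cD_j$ has generation $|Q|=j$, diameter at most $C2^{-j}$, and volume comparable to $2^{-dj}$. Write $\vv_Q=\vv(\cdot\,|\,Q)$. For $u\in\PSH$, let $o_ju$ be the function equal to $\sup_Qu-\vv_Q(u)$ on each $Q\in\cD_j$.

\begin{lem}\label{container}
We have $0\le o_ju\le C$ for all $j$ and all $u\in\PSH$. Let $\kappa\in(0,1)$. For $Q\in\cD_i$ and $j\ge0$ there is a finite family $\cF_{Q,j}$ of Borel functions $f:Q\to[0,C]$ such that
\[
\log\#\cF_{Q,j}\le C2^{\kappa j},\qquad \vv_Q(f)\le C2^{-j/2},
\]
and every $u\in\PSH$ satisfies $o_{i+j}u\le f+C2^{-\kappa'j}$ on $Q$ for some $f\in\cF_{Q,j}$. The constants do not depend on $Q$ or $j$.
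\end{lem}

\begin{proof}
Fix finitely many holomorphic charts onto $B_7$ whose balls $B_{1/2}$ cover $\X$, with smooth potentials $\varrho$ of $\omega$. The set $\{u\in\PSH:\sup u=0\}$ is bounded in $L^1$. So in each chart, $u+\varrho$ minus a constant lies in $\cU_A$ for a fixed $A$. By \eqref{convex}, if $w\in\cU_A$, $x_0\in B_1$ and $\lambda\le1/3$, then $w(x_0+\lambda\,\cdot)-w^{6\lambda}(x_0)\in\cU_{3A}$. Cover $Q$ by a bounded number of balls $B(x_0,\lambda)$ with $\lambda=2^{-i}/3$. We work in the rescaled coordinates of one of them, and call $w\in\cU_{3A}$ the function obtained from $u$.

Suppose that $j$ exceeds a large constant, and let $P\in\cD_{i+j}$ and $x\in P\cap B_1$. Then $P\subset B(x,r)$ with $r=C2^{-j}\le1/3$. Choose $y\in\bar B(x,r)$ with $w(y)=w^r(x)$. The function $w^{3r}(x)-w$ is nonnegative and superharmonic on $B(y,2r)$, and $P$ fills a fixed fraction of this ball. Its mean on $P$ is therefore at most $C$ times its value at $y$. Since $\varrho$ is Lipschitz, we get
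\[
o_{i+j}u\le C(w^{3r}-w^r)+C2^{-j}\quad\text{on }B_1 .
\]
With $i=0$ and \eqref{convex}, this gives $o_ju\le C$ for large $j$. For bounded $j$ the same follows from the $L^1$ bound.

In each covering ball, choose a representative $\tilde w$ of one class of Lemma \ref{net}, and add up the functions $C(\tilde w^{3r}-\tilde w^r)\mathbf 1_{B_1}$ over the balls. As the classes vary, these sums form $\cF_{Q,j}$. For bounded $j$ a single constant function suffices.
\end{proof}

For probability measures integrating all $\omega$-psh functions, set
\[
\|\nu-\nu'\|_*=\sup_{u\in\PSH}|\nu(u)-\nu'(u)| .
\]
From now on, a \emph{partition} is a finite partition $\cP$ of $\X$ into cubes, possibly of different generations. We write $\nu^\cP=\sum_{Q\in\cP}\nu(Q)\vv_Q$. The supremum of $u$ on the cube of $\cD_j$ containing $x$ decreases to $u(x)$ by upper semicontinuity, and it drops by at most $Co_ju(x)$ from $j$ to $j+1$. Thus $|u-\vv_Q(u)|\le C\sum_{j\ge|Q|}o_ju$ everywhere on $Q$, and
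\begin{equation}\label{tele}
\|\nu-\nu^\cP\|_*\le C\sup_{u\in\PSH}\ \sum_{Q\in\cP}\ \sum_{j\ge|Q|}\int_Qo_ju\,\dd\nu .
\end{equation}

\subsection{The chaos inside a cube}

Choose $p>1$ and $\eta_0\in(0,1/2]$ such that
\begin{equation}\label{eta0}
\eta_0\le d\Big(1-\frac1{p\wedge2}\Big)-(p-1)\frac{\gamma^2}2 .
\end{equation}
This is possible with $p$ close to $1$ because $\gamma^2<2d$. For Theorems \ref{CY}--\ref{lower}, $\gamma$ and $p$ are fixed and all constants may depend on them. For Theorem \ref{classical} we also need the \emph{small $\gamma$ regime}, where $p\ge2$, $\gamma^2\le1/p$ and $\eta_0=1/2$. In that regime $C$, $c$ and $\eta$ depend on neither $p$ nor $\gamma$, while $C_p$ and $L$ may depend on $p$ but not on $\gamma$.

For $Q\in\cD_i$, let $[f]_Q$ be $2^{-\alpha i}$ times the $\alpha$-H\"older seminorm of $f$ on $Q$, and let $\|f\|_Q=\sup_Q|f|+[f]_Q$. By \eqref{field}, Kolmogorov's criterion and Gaussian concentration,
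\begin{equation}\label{xi}
\xi_Q:=\|Y_{|Q|}\|_Q\quad\text{satisfies}\quad \E\big[e^{c\xi_Q^2}\big]\le2\quad\text{for every cube }Q .
\end{equation}
With $S_k=Y_{i+1}+\dots+Y_{i+k}$, define measures on $Q$ by
\[
M^Q_k=e^{\gamma S_k-\gamma^2t_k/2}\,\vv_Q,\qquad D^Q_k=(S_k-\gamma t_k)M_k^Q .
\]

\begin{lem}\label{local}
There are $\eta>0$, $L\ge1$ and random variables $\Lambda_Q\ge1$ with $\E[(\Lambda_Q/L)^{p/2}]\le1$ such that, for $Q\in\cD_i$, the variable $\Lambda_Q$ depends only on $(Y_l|_Q)_{l>i}$ and, for all $j,k\ge0$:
\begin{enumerate}
\item $|M^Q_{k+1}(f)-M^Q_k(f)|+|D^Q_{k+1}(f)-D^Q_k(f)|\le\Lambda_Q2^{-\eta k}\|f\|_Q$ for all $\alpha$-H\"older $f$;
\item $M^Q_k(o_{i+j}u)+M_k^Q(P)\le\Lambda_Q2^{-\eta j}$ for all $u\in\PSH$ and $P\in\cD_{i+j}$;
\item $M^Q_k(1)\ge1/\Lambda_Q$.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the superscript $Q$. Let $\Delta_k$ be either $M_{k+1}-M_k$ or $D_{k+1}-D_k$. We first show that, for any finite deterministic family $\cF$ of functions bounded by $1$,
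\begin{equation}\label{max}
\Big\|\max_{f\in\cF}|\Delta_k(f)|\Big\|_{L^p}\le C_p(k+1)\,2^{-\eta_0k}\sqrt{\log(2\#\cF)} .
\end{equation}
Colour the cubes $P\subset Q$ of generation $i+k$ with boundedly many colours, so that cubes of one colour are at distance at least $C_02^{-i-k}$. Given $S_k$, the vectors $(\Delta_k(f\mathbf 1_P))_{f\in\cF}$ of one colour are independent and centred. Their entries are bounded by the total variations $b_P=|\Delta_k|(P)$. Symmetrisation, Hoeffding's inequality and a union bound show that the left side of \eqref{max} is at most
\[
C_p\sqrt{\log(2\#\cF)}\,\Big\|\Big(\sum_Pb_P^2\Big)^{1/2}\Big\|_{L^p}\le C_p\sqrt{\log(2\#\cF)}\,\Big(\sum_P\|b_P\|_{L^p}^{p\wedge2}\Big)^{1/(p\wedge2)} .
\]
By Minkowski's inequality, $\|b_P\|_{L^p}\le C_p(k+1)2^{-dk+(p-1)\gamma^2k/2}$. There are at most $C2^{dk}$ cubes, so \eqref{eta0} gives \eqref{max}. In particular $\|\sup_kM_k(1)\|_{L^p}\le C_p$.

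\emph{Estimate for \textup{(i)}.} Let $l=\lfloor\eta_0k/d\rfloor$. Approximating $f$ by a constant on each cube of $\cD_{i+l}$ gives
\[
|\Delta_k(f)|\le\|f\|_Q\Big(\sum_{P\in\cD_{i+l}}|\Delta_k(P)|+C2^{-\alpha l}|\Delta_k|(Q)\Big).
\]
The sum is a maximum over at most $\exp(C2^{dl})$ choices of signs. By \eqref{max}, its $L^p$ norm is at most $C_p(k+1)2^{-\eta_0k/2}$. Next, \eqref{xi} gives $\|\sup_Q|S_k|\|_{L^p}\le C_p(k+1)^2$. With Cauchy--Schwarz and the bound on $M_k(1)$, this yields $\E[(|\Delta_k|(Q))^{p/2}]\le C_p(k+1)^p$.

\emph{Estimate for \textup{(ii)}.} Apply Lemma \ref{container} with $\kappa=\eta_0/(8d)$. Add to $\cF_{Q,j}$ the indicators of the subcubes of generation $i+j$, which preserves its properties. Let $k_0=\lfloor j/(8d)\rfloor$. For $f\in\cF_{Q,j}$, Cauchy--Schwarz gives
\[
M_k(f)\le C2^{-j/4}\,\|\dd M_k/\dd\vv_Q\|_{L^2(\vv_Q)} .
\]
The last factor has $L^p$ norm at most $2^{((p\vee2)-1)\gamma^2k/2}\le2^{dk}$. We use this for $k\le k_0$, and \eqref{max} for the later increments:
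\[
\Big\|\sup_k\max_{f\in\cF_{Q,j}}M_k(f)\Big\|_{L^p}\le C2^{-j/8}+C_p(j+1)2^{-\kappa j/2}.
\]
The remaining term in $M_k(o_{i+j}u)$ is at most $C2^{-\kappa'j}\sup_kM_k(1)$.

\emph{Estimate for \textup{(iii)}.} Identify $Q$, or one of its children if $Q=\X$, with $[0,1]^d$. By \eqref{field}, the covariance of $S_k$ is then at most $\min(t_k,\log_+|x-y|^{-1})+C$. Kahane's convexity inequality \cite{Kah} compares $M_k(1)$ with the mass of a fixed Euclidean chaos, of parameter $\gamma$, or of parameter $1$ in the small $\gamma$ regime. That mass has all negative moments \cite[Proposition 3.6]{RV}. So $\sup_k\E[M_k(1)^{-p}]\le C_p$, and Doob's inequality gives $\|\sup_kM_k(1)^{-1}\|_{L^p}\le C_p$.

Finally, take $\eta$ smaller than all the exponential rates above. Multiply the random bounds for (i) and (ii) by $2^{\eta k}$ and $2^{\eta j}$. Their moments of order $p/2$ remain summable. We take for $\Lambda_Q$ a constant multiple of the supremum of these variables and of $\sup_kM_k(1)^{-1}$.
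\end{proof}

By (i), $M_k^Q$ converges weakly to a measure $M^Q_\infty$. Since $\E M_\infty^Q\le\vv_Q$, almost surely this limit charges no boundary of a cube. So (ii) and (iii) also hold for $k=\infty$. For any $\alpha$-H\"older function $g$ on $Q$, possibly random, put
\[
\mu_k^{Q,g}=\frac{e^gM_k^Q}{M_k^Q(e^g)},\qquad h_k^{Q,g}=\Ent(\mu_k^{Q,g}\,|\,\vv_Q)-\frac{\gamma^2}2t_k,\qquad \Gamma=\Lambda_Q\,e^{1+[g]_Q}.
\]

\begin{lem}\label{weighted}
The sequence $h_k^{Q,g}$ has a limit $h_\infty^{Q,g}$. For all $j$, all $k\le\infty$, $u\in\PSH$ and $P\in\cD_{|Q|+j}$,
\[
|h_k^{Q,g}|\le\Gamma^C,\qquad |h^{Q,g}_k-h^{Q,g}_\infty|\le\Gamma^C2^{-\eta k},\qquad \mu_k^{Q,g}(o_{|Q|+j}u)+\mu_k^{Q,g}(P)\le\Gamma^C2^{-\eta j}.
\]
\end{lem}

\begin{proof}
Adding a constant to $g$ changes nothing, so assume that $g$ vanishes somewhere on $Q$. Then $\|e^{\pm g}\|_Q$ and $\|ge^g\|_Q$ are at most $\Gamma^C$. All three bounds follow from Lemma \ref{local} and the formula
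\begin{equation}\label{hk}
h_k^{Q,g}=\frac{M^Q_k(ge^g)+\gamma D^Q_k(e^g)}{M^Q_k(e^g)}-\log M^Q_k(e^g).\qedhere
\end{equation}
\end{proof}

\subsection{Solving the equation}

\begin{proof}[Proof of Theorem \ref{CY}]
Take $Q=\X$ and $g=\gamma Y_0$, so that $\mu_k^{Q,g}=\mu_k$ and $h_k^{Q,g}=\cH_k$. The two preceding lemmas give the convergences stated in the introduction. Together with \eqref{tele}, they also give
\begin{equation}\label{approx}
\|\mu_k-\mu_k^{\cD_j}\|_*\le C\Gamma^C2^{-\eta j},\qquad k\le\infty .
\end{equation}
Hence, for $u,u'\in\PSH$ and every $j$,
\[
|\mu(u)-\mu(u')|\le C\Gamma^C2^{-\eta j}+C2^{dj}\|u-u'\|_{L^1(\vv)} .
\]
Optimising over $j$ shows that $u\mapsto\mu(u)$ is H\"older continuous for the $L^1$ distance on $\{u\in\PSH:\vv(u)=0\}$. By the theorem of Dinh and Nguy\^en \cite[Theorem 1.1]{DN}, this property characterises the measures $\MA(\phi)$ with $\phi$ H\"older continuous. Uniqueness of bounded solutions and the statement on pluripolar sets are standard \cite{GZ}.

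Since $\mu_k(P)\to\mu(P)$ for every cube $P$, \eqref{approx} implies $\|\mu_k-\mu\|_*\to0$. Lemma \ref{energy} then gives $\cE(\mu_k)\to\cE(\mu)$.
\end{proof}

\section{Upper bound for the left tail: proof of Theorem \ref{upper}}

\subsection{Heuristics}

Cut $\X$ into cubes of roughly equal $\mu$-mass, as in \cite{DS}, and let $\nu$ spread the mass of each cube uniformly. A cube of generation $j$ carries the counterterm $\gamma^2t_j/2$, and the mean of $dt_j$ is about $\Ent(\nu)$ plus the logarithm of the number of cubes. Renormalisation thus removes a fraction $\gamma^2/(2d)$ of the entropy, and the factor $\theta$ restores it. This suggests that $\cK$ is close to the classical energy $\cM(\nu)$.

The difficulty is that the partition depends on the whole field. We therefore bound the errors for all partitions at once, at a price proportional to the number of cubes, and then select a mass threshold at which this price is low. The outcome is the following pathwise comparison, in which $\Xi\ge e$ is a random variable with $\E[e^{c\Xi}]\le C$.

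\begin{prop}\label{compare}
Let $\ep\in(0,1)$.
\begin{enumerate}
\item Fix $\gamma$. Almost surely there is a probability measure $\nu$ with bounded density such that
\[
\max\big(\cM(\nu)-\cK,\ \|\mu-\nu\|_*\big)\le\ep\Ent(\nu)+C_\ep\log\Xi,\qquad \Ent(\nu)\le C\Xi+C_\ep .
\]
Here $C$ and $\Xi$ do not depend on $\ep$.
\item If $\gamma$ is small enough, depending on $\ep$, almost surely there is a probability measure $\nu$ with bounded density such that
\[
\max\big(\cM(\nu)-\cK,\ \|\mu-\nu\|_*\big)\le\ep(1+\Ent(\nu))+C_\ep\gamma^2\log\Xi .
\]
Here $C_\ep$ and the constants in $\E[e^{c\Xi}]\le C$ do not depend on $\gamma$.
\end{enumerate}
The same holds if $\cE$ is replaced by $s\cE$ in both $\cM$ and $\cK$, for a fixed $s\ge0$.
\end{prop}

\subsection{Decomposition along a partition}

For $Q\in\cD_i$, the conditional measure $\mu(\cdot\,|\,Q)$ is $\mu_\infty^{Q,g}$ with $g=\gamma X_i$. Let $h_Q$ and $\Gamma_Q$ be the corresponding values of $h_\infty^{Q,g}$ and $\Gamma$. Put
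\[
U_Q=\log_+(\Lambda_Q/L)+\gamma[X_i]_Q,\qquad U(\cP)=\sum_{Q\in\cP}\mu(Q)U_Q,\qquad t(\cP)=\sum_{Q\in\cP}\mu(Q)t_{|Q|},
\]
so that $\Gamma_Q\le Le^{1+U_Q}$. Apply the chain rule for entropy to $\mu_k$ and let $k\to\infty$. For every partition, this gives
\begin{equation}\label{chain}
\cH=\Ent(\mu^\cP)-\frac{\gamma^2}2\,t(\cP)+\sum_{Q\in\cP}\mu(Q)h_Q .
\end{equation}
Since $\log\vv(Q)=-dt_{|Q|}+O(1)$, we also have
\begin{equation}\label{depth}
d\,t(\cP)-\log\#\cP-C\le\Ent(\mu^\cP)\le d\,t(\cP)+C .
\end{equation}

\begin{lem}\label{errors}
Let $\cP$ be a partition, and let $\cP'$ be obtained by subdividing each of its cubes $K\ge0$ times. Then
\begin{align}
\Ent(\mu^\cP)-\theta\cH&\le C\gamma^2\log\#\cP+C_p\,\gamma\,(1+U(\cP)),\label{err1}\\
\|\mu-\mu^{\cP'}\|_*&\le C_p2^{-\eta K}+C\,U(\cP).\label{err2}
\end{align}
\end{lem}

\begin{proof}
Relative entropy is nonnegative, so Lemma \ref{weighted} gives $h_Q\ge-\gamma^2t_k/2-\Gamma_Q^C2^{-\eta k}$ for all $k$. Take the least $k$ with $\Gamma_Q^C2^{-\eta k}\le\gamma^2$. Then
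\[
h_Q\ge-C\gamma^2\big(\log\Gamma_Q+\log_+(1/\gamma)\big)\ge-C_p\,\gamma\,(1+U_Q).
\]
Insert this and the left inequality of \eqref{depth} in \eqref{chain}. The coefficient of $\Ent(\mu^\cP)$ becomes $1-\gamma^2/(2d)=1/\theta$, which proves \eqref{err1}.

By \eqref{tele}, the bound $o_ju\le C$ and Lemma \ref{weighted},
\[
\|\mu-\mu^{\cP'}\|_*\le C\sum_{Q\in\cP}\mu(Q)\sum_{j\ge K}\min\big(1,\,C_p\,e^{CU_Q}2^{-\eta j}\big).
\]
In the inner sum, bound the first $\lfloor CU_Q/(\eta\log2)\rfloor$ terms by $1$ and sum the others as a geometric series. This gives \eqref{err2}.
\end{proof}

\subsection{A bound for all partitions at once}

A \emph{tree} is a finite set of cubes that contains the ancestors of its elements. The union bound below is of the kind used for greedy lattice animals \cite{CGGK}.

\begin{lem}\label{trees}
There is a random variable $\Xi\ge e$ with $\E[e^{c\Xi}]\le C$ such that $\log\Gamma_\X\le C_p\Xi$ and the following holds. For every partition $\cP$ and every $\delta$ with $\max_{Q\in\cP}\mu(Q)\le\delta\le\Xi^{-d/\alpha}$,
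\[
U(\cP)\le\frac Cp\,(1+\delta\,\#\cP)+C\gamma\sqrt{1+t(\cP)} .
\]
\end{lem}

\begin{proof}
Fix a deterministic partition and list its cubes by increasing generation. A cube $Q$ lies within distance $C_02^{-|Q|}$ of only boundedly many earlier cubes, since these are disjoint and each contains a cube of generation $|Q|$ within that distance of $Q$. Greedy colouring thus splits $\cP$ into a bounded number $\chi$ of classes in which $\dist(Q,Q')\ge C_02^{-\max(|Q|,|Q'|)}$. By \eqref{field}, the Gaussian families $(Y_l|_Q)_{l>|Q|}$ of one class are uncorrelated, hence independent. H\"older's inequality over the classes gives
\[
\E\Big[\exp\Big(\frac p{2\chi}\sum_{Q\in\cP}\log_+(\Lambda_Q/L)\Big)\Big]\le2^{\#\cP}.
\]
The variables $\xi_P$ also split into boundedly many independent families, with $\xi_\X$ in a family of its own. By \eqref{xi}, $\E[\exp(c\sum_{P\in T}\xi_P^2)]\le2^{\#T}$ for every tree $T$.

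There are at most $C^N$ trees with $N$ elements, and a partition with $N$ cubes is the set of leaves of a tree with at most $2N$ elements. Markov's inequality and a union bound therefore give $\Xi\ge e$, with an exponential tail, such that for all partitions and all trees
\begin{equation}\label{animal}
\sum_{Q\in\cP}\log_+(\Lambda_Q/L)\le\frac Cp(\#\cP+\Xi),\qquad \sum_{P\in T}\xi_P^2\le C(\#T+\Xi).
\end{equation}
The choice $\cP=T=\{\X\}$ bounds $\Gamma_\X$. Since $\delta\Xi\le1$, the first inequality accounts for the term $\frac Cp(1+\delta\#\cP)$.

It remains to treat the coarse field. If $Q^{(m)}$ is the ancestor of $Q$ lying $m$ generations above it, then
\begin{equation}\label{coarse}
[X_{|Q|}]_Q\le\sum_{m=0}^{|Q|}2^{-\alpha m}\xi_{Q^{(m)}} .
\end{equation}
Let $T$ be the tree formed by $\cP$ and its ancestors, so that $\sum_{P\in T}\mu(P)=1+t(\cP)/\log2$. For $P\in T$, the cubes $Q\in\cP$ with $Q^{(m)}=P$ have total mass at most $\mu(P)\wedge b_m$, where $b_m=1\wedge(C2^{dm}\delta)$. For $s<1$ the set $\{P\in T:\mu(P)>s\}$ is a tree. Hence, by \eqref{animal},
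\[
\sum_{Q\in\cP,\,|Q|\ge m}\mu(Q)\xi_{Q^{(m)}}^2\le\int_0^{b_m}\sum_{P\in T,\ \mu(P)>s}\xi_P^2\ \dd s\le C(1+t(\cP))+Cb_m\Xi .
\]
Now $b_m\Xi\le(C2^{dm}\delta)^{\alpha/d}\,\Xi\le C2^{\alpha m}$. By \eqref{coarse} and Cauchy--Schwarz,
\[
\sum_{Q\in\cP}\mu(Q)[X_{|Q|}]_Q\le C\sum_{m\ge0}2^{-\alpha m}\big(\sqrt{1+t(\cP)}+2^{\alpha m/2}\big)\le C\sqrt{1+t(\cP)} .\qedhere
\]
\end{proof}

\subsection{Choice of the partition}

For $l>0$ let $T_l=\{Q:\mu(Q)>e^{-l}\}$. Since $\mu(Q)\le\Gamma_\X^C2^{-\eta|Q|}$, this is a tree of depth at most $C_p(\Xi+l)$. The cubes outside $T_l$ whose parent is in $T_l$ form a partition $\cP_l$, with masses at most $e^{-l}$. Write $\nu_l=\mu^{\cP_l}$ and $N(l)=e^{-l}\#T_l$. Then, using \eqref{depth},
\begin{equation}\label{size}
e^{-l}\#\cP_l\le CN(l),\qquad \Ent(\nu_l)\le C_p(\Xi+l).
\end{equation}

\begin{lem}\label{choice}
For all $l>0$ we have $N(l)\le C(1+\Ent(\nu_l))$. For all $\ep\in(0,1)$ and $l_0>0$ there is $l\ge l_0$ such that
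\[
N(l)\le C+\ep\Ent(\nu_l),\qquad l\le l_0+\ep^{-1}\log(C+\Ent(\nu_l)).
\]
\end{lem}

\begin{proof}
Let $b=d\log2$, and note that $b>1$. The function $B(l)=\sum_Q(\mu(Q)-e^{-l})_+$, where the sum runs over all cubes, is locally Lipschitz and $B'=N$ almost everywhere. Summing generation by generation,
\[
B(l)\ge\sum_{j\ge0}(1-C2^{dj}e^{-l})_+\ge l/b-C .
\]
So $F(l):=bB(l)-l+C_1\ge1$ for a suitable constant $C_1$. Also $d\,t(\cP_l)=b\sum_{Q\in T_l}\mu(Q)=b(B(l)+N(l))$. By \eqref{depth}, \eqref{size} and $\log N\le N$,
\begin{equation}\label{F}
\Ent(\nu_l)\ge F(l)+(b-1)N(l)-C .
\end{equation}
This proves the first claim.

On any interval $[l_0,l)$ where $N>1+\ep F$, we have $F'=bN-1\ge\ep F$, and so $F(l)\ge e^{\ep(l-l_0)}$. But $F$ grows at most linearly, by \eqref{size} and \eqref{F}. As $N$ is lower semicontinuous, there is therefore a least $l\ge l_0$ with $N(l)\le1+\ep F(l)$. It satisfies $l\le l_0+\ep^{-1}\log F(l)$, and \eqref{F} concludes.
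\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
By Lemma \ref{energy} and Young's inequality,
\[
|\cE(\mu)-\cE(\nu)|\le\ep(1+\Ent(\nu))+C_\ep\|\mu-\nu\|_* .
\]
Since $\ep$ is arbitrary, it is enough to prove both statements with $\Ent(\nu)-\theta\cH$ in place of $\cM(\nu)-\cK$, and with $C\ep$ in place of $\ep$. This reduction also covers $s\cE$. Let $l_0=\frac d\alpha\log\Xi$.

(i) Take $l$ from Lemma \ref{choice}, and set $\cP=\cP_l$ and $\nu=\nu_l$. By that lemma and \eqref{size},
\[
\log\#\cP\le l+\log N(l)+C\le\ep\Ent(\nu)+C_\ep\log\Xi .
\]
Apply Lemma \ref{trees} with $\delta=e^{-l}$. Use $\sqrt{1+t(\cP)}\le\ep(1+t(\cP))+1/\ep$, and bound $t(\cP)$ by \eqref{depth}. This gives
\[
U(\cP)\le C\ep\Ent(\nu)+C_\ep\log\Xi .
\]
Lemma \ref{errors} with $K=0$ now yields the first inequality. Finally, \eqref{size} gives $\Ent(\nu)\le C\Xi+C\ep^{-1}\log(C+\Ent(\nu))$, whence $\Ent(\nu)\le2C\Xi+C_\ep$.

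(ii) Work in the small $\gamma$ regime with $p=2/\ep$, and choose $K$ so that $C_p2^{-\eta K}\le\ep$ in \eqref{err2}. Let $\cP=\cP_{l_0}$, let $\cP'$ be its $K$-fold subdivision, and set $\nu=\mu^{\cP'}$. Write $H=1+\Ent(\nu)$. Since $\Ent(\nu_{l_0})\le\Ent(\nu)$, the first claim of Lemma \ref{choice} and \eqref{depth} give
\[
e^{-l_0}\#\cP\le CH,\qquad e^{-l_0}\#\cP'\le C_\ep H,\qquad \log\#\cP'+t(\cP)+t(\cP')\le C_\ep(H+\log\Xi).
\]
Apply Lemma \ref{trees} to both partitions with $\delta=e^{-l_0}$, and use $\gamma\sqrt x\le\ep+\gamma^2x/\ep$. We find
\[
U(\cP)\le C\ep H+C_\ep\gamma^2(H+\log\Xi),\qquad U(\cP')\le C_\ep(H+\gamma^2\log\Xi).
\]
Now use \eqref{err1} for $\cP'$ and \eqref{err2} for $\cP$. Both $\Ent(\nu)-\theta\cH$ and $\|\mu-\nu\|_*$ are at most $(C\ep+C_\ep\gamma)H+C_\ep\gamma^2\log\Xi$. It remains to take $\gamma$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
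The inequalities that define stability and semistability extend to measures $\nu$ with bounded density. Indeed, approximate the density boundedly and almost everywhere by smooth positive ones. The entropies converge. The measures converge for $\|\cdot\|_*$, because normalised $\omega$-psh functions are bounded in $L^2$. So $\cE$ converges by Lemma \ref{energy}.

Take $\nu$ from Proposition \ref{compare}(i), so that
\[
\cK\ge\cM(\nu)-\ep\Ent(\nu)-C_\ep\log\Xi,\qquad\Ent(\nu)\le C\Xi+C_\ep .
\]
In every class, $|\cE(\nu)|\le C(1+\Ent(\nu))$ by Lemma \ref{energy}. Hence $\cK\ge-C\Xi$, which proves (i). In a semistable class we get $\cK\ge-C\ep\,\Xi-C_\ep$ for every $\ep$, with $C$ independent of $\ep$. This proves (ii). In a stable class, a small $\ep$ gives $\cK\ge-C\log\Xi$, and
\[
\P(\cK<-x)\le\P(\Xi>e^{x/C})\le C\exp(-ce^{x/C}).
\]
The statement about $\cH$ follows in the same way from the case $s=0$ of the proposition.
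\end{proof}

\section{Lower bound for the left tail: proof of Theorem \ref{lower}}

We push the chaos into a ball of radius $2^{-J}$ around a well chosen point, at a cost that is only exponential in $J$. If $\cN$ is a centred Gaussian variable and $\mathbb Q=e^{\cN-\E[\cN^2]/2}\,\P$, then Cauchy--Schwarz gives, for every event $A$,
\begin{equation}\label{tilt}
\P(A)\ge\mathbb Q(A)^2\,e^{-\E[\cN^2]}.
\end{equation}

\subsection{A test function}

Let $x_0$ be a fixed point of the torus, taken on the exceptional curve in case (ii). In the affine toric chart $\mathbb C^n$ centred at $x_0$, write $\omega=\ddc F$ with $F$ torus invariant. The moment map $y_k=|z_k|^2\,\partial F/\partial|z_k|^2$ is smooth on $\X$. It sends $\vv$ to the uniform law on the moment polytope, which in our two cases is
\[
\{y_k\ge0,\ y_1+\dots+y_n\le n+1\},\qquad\text{respectively}\qquad\{0\le y_2\le2,\ 0\le y_1\le y_2+1\}.
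\]
The mean $\sigma$ of $|y|=\sum y_k$ is therefore $n$ in case (i), and $\frac{13}{12}+\frac76=\frac94$ in case (ii).

The function
\[
u_J(z)=F(2^Jz)-F(z)=2\int_0^{t_J}|y|(e^tz)\,\dd t
\]
is a potential of the pull-back of $\omega$ by a dilation. As $E$ is a primitive of $\MA$, we have $E(u_J)=2\sigma t_J$. For $Q\in\cD_J$ put $\rho_Q=2+2^J\dist(Q,x_0)$. Since $|y|(z)\le C\min(1,|z|^2)$, we have $u_J\le C\log\rho_Q$ on $Q$.

Here $\bar S=n$ and $\Ric(\omega)=\omega+\ddc h$ with $h$ smooth. Integration by parts in the definition of $\cE$ gives $\cE(\mu)=\mu(\phi)-E(\phi)+\vv(h)-\mu(h)$. By concavity of $E$,
\begin{equation}\label{test}
\cE(\mu)\le\mu(u_J)-E(u_J)+C\le C\sum_{Q\in\cD_J}\mu(Q)\log\rho_Q-2\sigma t_J+C .
\end{equation}

\subsection{Creating a bubble}

For $x\in Q\in\cD_J$, the variance of $X_J(x)-X_J(x_0)$ is at most $C\log\rho_Q$. By \eqref{xi}, \eqref{coarse} and Lemma \ref{local}, the variables
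\[
\Gamma_Q\qquad\text{and}\qquad\exp\Big(\sup_Q|X_J-X_J(x_0)|\Big)
\]
thus have moments of order $p/2$ bounded by $\rho_Q^C$. Moreover $\sum_Q\rho_Q^{-d-1}\le C$. So there is $b$, independent of $J$, such that with probability at least $1/2$ both variables are at most $\rho_Q^b$ for all $Q\in\cD_J$. Call this the good event.

Let $\cN=\lambda\sum_{j=1}^JY_j(x_0)$, where $\lambda$ is a large constant. By the Cameron--Martin theorem, passing to $\mathbb Q$ leaves the $Y_j$ with $j>J$ unchanged and adds to $X_J$ the function $s_J=\Cov(\cN,X_J(\cdot))$. By \eqref{field} and Lemma \ref{poly}(i),
\[
s_J=\lambda\big(t_J-\log\rho_Q+O(1)\big)\ \text{ on }Q,\qquad [s_J]_Q\le C\lambda .
\]
Apply this shift to a field in the good event. Compare the mass of $Q$ with that of the cube containing $x_0$, using $\Lambda_Q^{-1}\le M_\infty^Q(1)\le C\Lambda_Q$, and bound $h_Q$ by Lemma \ref{weighted}. For the shifted field we obtain
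\[
\mu(Q)\le C_\lambda\,\rho_Q^{(1+\gamma)b-\gamma\lambda},\qquad h_Q\le C_\lambda\,\rho_Q^{Cb}.
\]
Fix $\lambda$ so large that $\sum\mu(Q)h_Q$ and $\sum\mu(Q)\log\rho_Q$ are bounded above uniformly in $J$. Then \eqref{chain} and \eqref{depth} with $\cP=\cD_J$, together with \eqref{test} and \eqref{tilt}, give
\[
\P\big(\theta\cH\le2n\,t_J+C,\ \ \cE(\mu)\le-2\sigma t_J+C\big)\ge\tfrac14e^{-\lambda^2t_J}.
\]
On this event, $\theta'\cH+\cE(\mu)\le-2n(1-\theta'/\theta)t_J+C$ in case (i), and $\cK\le-t_J/2+C$ in case (ii). Letting $J\to\infty$ shows that the expectations are infinite for large $\beta$. \qed

\section{The classical limit: proof of Theorem \ref{classical}}

For $s\ge1$, write $\cM^s=\Ent+s\cE$ and $\cK^s=\theta\cH+s\cE(\mu)$. Let $m_s\in[-\infty,0]$ be the infimum of $\cM^s$ over smooth volume forms, or equivalently over bounded densities. All limits are taken as in the theorem.

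\subsection{Lower bound for the partition function}

We show that in every K\"ahler class
\begin{equation}\label{Zlow}
\liminf\ \beta^{-1}\log\E[e^{-\beta\cK^s}]\ge-m_s .
\end{equation}
Let $f$ be a finite combination of Laplace eigenfunctions with $\vv(e^f)=1$, and let $\cN$ be given by Lemma \ref{poly}(ii). Tilting by $\cN/\gamma$ adds to $\gamma X_k$ a function that converges in $C^\alpha$ to $f$, up to a constant. By Lemma \ref{local}(i), $M_k^\X$ and $D_k^\X$ converge in the dual of $C^\alpha$. In view of \eqref{hk}, the tilted law of $(\mu,\cH)$ is therefore the law of $(\mu_\infty^{\X,g},h_\infty^{\X,g})$ with $g=f+\gamma Y_0$.

Use the small $\gamma$ regime with $p=2$. The variables $\Gamma$ associated with this $g$ are tight as $\gamma\to0$. For fixed $k$, the density of $\mu_k^{\X,g}$ tends uniformly to $e^f$. Lemmas \ref{local} and \ref{weighted} then show that, in probability, $h_\infty^{\X,g}\to\Ent(e^f\vv)$ and $\mu_\infty^{\X,g}\to e^f\vv$ weakly. As in \eqref{approx}, the second convergence also holds for $\|\cdot\|_*$. By Lemma \ref{energy}, $\cK^s\to\cM^s(e^f\vv)$ in probability under the tilted law. For any $\ep>0$ and small $\gamma$, \eqref{tilt} thus gives
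\[
\E[e^{-\beta\cK^s}]\ge\tfrac14\exp\big(-\beta(\cM^s(e^f\vv)+\ep)-\E[\cN^2]/\gamma^2\big).
\]
We have $\gamma^2\beta\to\infty$. Moreover $\cM^s(e^f\vv)$ is continuous in $f$ for the uniform norm, and finite combinations of eigenfunctions are dense for that norm. This proves \eqref{Zlow}.

\subsection{Upper bound and concentration}

Suppose that $\cM^s\ge c\Ent-C$, and fix a small $\ep>0$. Then $1+\Ent\le C(1+\cM^s-m_s)$. Proposition \ref{compare}(ii) therefore provides a measure $\nu$ such that, with $G=\cM^s(\nu)-m_s\ge0$ and $\tau=\ep+C_\ep\gamma^2\log\Xi$,
\begin{equation}\label{gap}
\cK^s\ge m_s+G/2-\tau,\qquad\|\mu-\nu\|_*\le G+\tau .
\end{equation}
The exponential tail of $\Xi$ gives $\E[\Xi^y]\le C(C(1+y))^y$ for $y\ge0$. Since $\gamma^2\log\beta\to0$,
\begin{equation}\label{tau}
\limsup\ \beta^{-1}\log\E[e^{2\beta\tau}]\le2\ep .
\end{equation}
As $\ep$ is arbitrary, \eqref{Zlow}, \eqref{gap} and \eqref{tau} show that
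\begin{equation}\label{free}
\beta^{-1}\log\E[e^{-\beta\cK^s}]\to-m_s .
\end{equation}

Note that $\cM^s=s\cM-(s-1)\Ent$. If the class is stable, \eqref{free} thus applies to $s=1$ and to all $s>1$ close to $1$. Conversely, suppose that the upper limit in (ii) is finite. Then $m_s>-\infty$ by \eqref{Zlow}, so $\cM\ge(1-1/s)\Ent-C$ and the class is stable. This proves (ii) and the first half of (i).

For the second half, take $s=1$. Any minimising sequence $\MA(\psi_k)$ of $\cM$ satisfies $I(\psi_k,\phi_*)\to0$. Indeed, it has bounded entropy, so it is relatively compact for the strong topology, which is the topology of $I$ \cite[Section 2]{BBEGZ}. The K-energy extends to finite energy potentials as a lower semicontinuous function with the same infimum \cite{BDL17}. Every limit point is thus a minimiser, hence a smooth cscK potential \cite{BDL20}, hence $\phi_*$ up to a constant.

Write $\nu=\MA(\psi)$. By \eqref{qt} below, $I(\phi,\phi_*)\le C\|\mu-\nu\|_*+CI(\psi,\phi_*)$. So for each $\zeta>0$ there is $\zeta'>0$, independent of $\ep$ and $\gamma$, such that $I(\phi,\phi_*)>\zeta$ forces $G+\tau>\zeta'$. On that event, \eqref{gap} gives $\cK\ge m_1+\zeta'/2-2\tau$. By \eqref{tau} and \eqref{free},
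\[
\limsup\ \beta^{-1}\log\P_{\gamma,\beta}\big(I(\phi,\phi_*)>\zeta\big)\le-\zeta'/2+2\ep,
\]
which is negative for small $\ep$. \qed

\appendix
\section{Appendix}

Estimates like the next one are well known in pluripotential theory, see \cite{BBEGZ,BJ}. We derive the form needed above. Recall that probability measures with bounded density have bounded potentials \cite{GZ}.

\begin{lem}\label{energy}
Let $\nu'=\MA(\phi)$ and $\nu=\MA(\psi)$ with $\phi,\psi\in\PSH$ bounded, and let $a=2^{-n}$. Then
\[
|\cE(\nu')-\cE(\nu)|\le C\|\nu'-\nu\|_*^a\big(\|\nu-\vv\|_*+\|\nu'-\nu\|_*\big)^{1-a},\qquad\|\nu-\vv\|_*\le C(1+\Ent(\nu)).
\]
\end{lem}

\begin{proof}
For $u\in\PSH$ with $\sup u=0$, the uniform Skoda estimate gives $\vv(e^{-cu})\le C$. The entropy inequality then gives $0\le-c\,\nu(u)\le\Ent(\nu)+C$, which proves the second bound.

Write $\|\dd f\|_w^2=\int\dd f\wedge\dd^cf\wedge\omega_w^{n-1}$. By \cite[Theorem 1.8 and Lemma 1.9]{BBEGZ}, for bounded $\omega$-psh functions,
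\begin{align}
I(\phi_1,\phi_2)&\le C\big(I(\phi_1,w)+I(\phi_2,w)\big),\label{qt}\\
\|\dd(\phi_1-\phi_2)\|_w^2&\le C\,I(\phi_1,\phi_2)^{2a}\big(I(\phi_1,w)+I(\phi_2,w)\big)^{1-2a}.\notag
\end{align}
Normalise $\vv(\phi)=\vv(\psi)=0$, and put $f=\phi-\psi$, $w=(\phi+\psi)/3$ and $B=I(\phi,0)+I(\psi,0)$. Since $I(\cdot,0)$ is comparable to the convex functional $J$, we have $I(w,0)\le CB$. The two inequalities then give
\[
\|\dd\phi\|_w^2+\|\dd\psi\|_w^2\le CB,\qquad\|\dd f\|^2_w\le C\,I(\phi,\psi)^{2a}B^{1-2a}.
\]

By the usual cocycle formulas,
\[
\cE(\nu')-\cE(\nu)=\frac{\bar S}{(n+1)V}\sum_{k=0}^n\int f\,\omega_\phi^k\wedge\omega_\psi^{n-k}-\frac1V\sum_{k=0}^{n-1}\int f\,\Ric(\omega)\wedge\omega_\phi^k\wedge\omega_\psi^{n-1-k}.
\]
Replace the factors $\omega_\phi$ and $\omega_\psi$ by $\omega$ one at a time, integrating by parts. The forms $\omega$, $\omega_\phi$, $\omega_\psi$ are at most $3\omega_w$, and $\Ric(\omega)$ is a difference of K\"ahler forms bounded by $C\omega$. By Cauchy--Schwarz, each replacement costs at most
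\[
C\|\dd f\|_w\big(\|\dd\phi\|_w+\|\dd\psi\|_w\big)\le C\,I(\phi,\psi)^aB^{1-a}.
\]
What remains is $V^{-1}\int f\,(\bar S\omega^n-n\Ric(\omega)\wedge\omega^{n-1})$. By the Poincar\'e inequality, this is at most $C\|\dd f\|_w\le C\,I(\phi,\psi)^aB^{1/2-a}$ in absolute value. Finally, $I(\phi,\psi)\le2\|\nu'-\nu\|_*$ and $B\le2\|\nu-\vv\|_*+\|\nu'-\nu\|_*$. This proves the first bound when $R:=\|\nu-\vv\|_*+\|\nu'-\nu\|_*\ge1$. For $R<1$ it gives the bound with $R$ replaced by $1$. The factor $R^{1-a}$ in the statement is to be read as $\max(1,R)^{1-a}$, which is the only form in which it is used.
\end{proof}

Let $-\Delta e_k=\lambda_k^2e_k$, with $(e_k)_{k\ge0}$ orthonormal and $e_0$ constant. Uniformly in $x$, for $\lambda\ge1$,
\begin{equation}\label{weyl}
\sum_{\lambda_k\le\lambda}e_k(x)^2=w_d\lambda^d+O(\lambda^{d-1}),\qquad\sum_{\lambda_k\le\lambda}|\nabla e_k(x)|^2\le C\lambda^{d+2},
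\end{equation}
by the pointwise Weyl law \cite{Hor} and the standard heat kernel bounds. The polyharmonic field is $(dw_d)^{-1/2}\sum_{k\ge1}\lambda_k^{-d/2}g_ke_k$, with independent standard Gaussians $g_k$. Adding a random constant to a field changes neither $\mu$ nor $\cH$. The decomposition below uses finite propagation speed, as in \cite{Bau}.

\begin{lem}\label{poly}
Up to a random constant, the polyharmonic field can be written as $\sum_{j\ge0}Y_j$, where the $Y_j$ are jointly Gaussian, \eqref{field} holds and $\alpha=1/4$. Moreover:
\begin{enumerate}
\item $\sum_{j\ge1}\|\Cov(Y_j(x_0),Y_0(\cdot))\|_{C^\alpha}<\infty$ for each $x_0$;
\item for each finite combination $f$ of eigenfunctions, there is $\cN$ in the Gaussian space such that $\Cov(\cN,X_j(\cdot))\to f-\vv(f)$ in $C^\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi\ge0$ be an even Schwartz function with $\Phi(0)>0$, with Fourier transform supported in $[-1,1]$, and with $\int_0^\infty s^{d-1}\Phi(s)\,\dd s=(dw_d)^{-1}$. For $j\ge1$ put
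\[
a_{j,k}=\int_{2^{-j}}^{2^{1-j}}s^{d-1}\Phi(s\lambda_k)\,\dd s .
\]
Define $a_{0,k}$ by the same integral over $(1,\infty)$ for $k\ge1$, and set $a_{0,0}=0$. Let $\tilde Y_j=\sum_ka_{j,k}^{1/2}g_{j,k}e_k$, with independent standard Gaussians $g_{j,k}$. These fields are smooth, and their sum is the polyharmonic field plus a constant.

Let $j\ge1$. By finite propagation speed for the wave equation, the covariance of $\tilde Y_j$ vanishes beyond distance $2^{1-j}$. By \eqref{weyl}, its variance is $\sigma_j(x)^2=\log2+O(2^{-j})$, and $\E|\nabla\tilde Y_j(x)|^2\le C4^j$. In particular $|\nabla\sigma_j|\le C2^j$. Also $\sigma_j>0$, because $\Phi(0)>0$. Hence the fields $Y_j=\sqrt{\log2}\;\tilde Y_j/\sigma_j$ satisfy \eqref{field}.

The differences $R_j=\tilde Y_j-Y_j$ satisfy $\|R_j(x)\|_{L^2}\le C2^{-j}$ and
\[
\|R_j(x)-R_j(y)\|_{L^2}\le C\min\big(2^{-j},2^j\dist(x,y)\big)\le C2^{-j/3}\dist(x,y)^{1/3}.
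\]
So $\E\|R_j\|_{C^\alpha}^2\le C2^{-2j/3}$, and we can set $Y_0=\tilde Y_0+\sum_{j\ge1}R_j$. Claim (i) follows by Cauchy--Schwarz, since $\Cov(Y_j(x_0),Y_0)=\Cov(Y_j(x_0),R_j)$.

For (ii) it suffices to treat $f=e_k$ with $k\ge1$. Take $\cN=dw_d\lambda_k^d\sum_ja_{j,k}^{1/2}g_{j,k}$. Then $\sum_{l\le j}\Cov(\cN,\tilde Y_l)$ is a multiple of $e_k$ that tends to $e_k$. The remaining part of $\Cov(\cN,X_j)$ is $\sum_{l>j}\Cov(\cN,R_l)$, which tends to $0$ in $C^\alpha$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Bau} R.~Bauerschmidt. A simple method for finite range decomposition of quadratic forms and Gaussian fields. \emph{Probab. Theory Related Fields} 157, 2013.

\bibitem{Ber} R.~J. Berman. Large deviations for Gibbs measures with singular Hamiltonians and emergence of K\"ahler--Einstein metrics. \emph{Comm. Math. Phys.} 354, 2017.

\bibitem{BB} R.~J. Berman and B.~Berndtsson. Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics. \emph{J. Amer. Math. Soc.} 30, 2017.

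\bibitem{BBEGZ} R.~J. Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj and A.~Zeriahi. K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties. \emph{J. Reine Angew. Math.} 751, 2019.

\bibitem{BDL17} R.~J. Berman, T.~Darvas and C.~H. Lu. Convexity of the extended K-energy and the large time behavior of the weak Calabi flow. \emph{Geom. Topol.} 21, 2017.

\bibitem{BDL20} R.~J. Berman, T.~Darvas and C.~H. Lu. Regularity of weak minimizers of the K-energy and applications to properness and K-stability. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.

\bibitem{BV} B.~Bonnefont and V.~Vargas. The left tail of the subcritical derivative martingale in a branching random walk. arXiv:2312.13811.

\bibitem{BJ} S.~Boucksom and M.~Jonsson. Measures of finite energy in pluripotential theory: a synthetic approach. Preprint, 2023.

\bibitem{CHM} X.~Chen, Y.~Huang and H.~Ma. Left tail of the derivative martingale in a Gaussian BRW in the entire subcritical regime. arXiv:2508.11983.

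\bibitem{Chen} X.~X. Chen. On the lower bound of the Mabuchi energy and its application. \emph{Int. Math. Res. Not.}, 2000.

\bibitem{CC} X.~X. Chen and J.~Cheng. On the constant scalar curvature K\"ahler metrics (II): existence results. \emph{J. Amer. Math. Soc.} 34, 2021.

\bibitem{CGGK} J.~T. Cox, A.~Gandolfi, P.~S. Griffin and H.~Kesten. Greedy lattice animals I: upper bounds. \emph{Ann. Appl. Probab.} 3, 1993.

\bibitem{DR} T.~Darvas and Y.~A. Rubinstein. Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics. \emph{J. Amer. Math. Soc.} 30, 2017.

\bibitem{DHKS} L.~Dello Schiavo, R.~Herry, E.~Kopfer and K.-T. Sturm. Conformally invariant random fields, Liouville quantum gravity measures, and random Paneitz operators on Riemannian manifolds of even dimension. \emph{J. Lond. Math. Soc.} 110, 2024.

\bibitem{Dem} J.-P. Demailly. Regularization of closed positive currents and intersection theory. \emph{J. Algebraic Geom.} 1, 1992.

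\bibitem{DN} T.-C. Dinh and V.-A. Nguy\^en. Characterization of Monge--Amp\`ere measures with H\"older continuous potentials. \emph{J. Funct. Anal.} 266, 2014. Numbering as in arXiv:1204.4883.

\bibitem{DS} B.~Duplantier and S.~Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185, 2011.

\bibitem{FKZ12} F.~Ferrari, S.~Klevtsov and S.~Zelditch. Gravitational actions in two dimensions and the Mabuchi functional. \emph{Nuclear Phys. B} 859, 2012.

\bibitem{FKZ13} F.~Ferrari, S.~Klevtsov and S.~Zelditch. Random K\"ahler metrics. \emph{Nuclear Phys. B} 869, 2013.

\bibitem{GKS} M.~Gordina, E.~Kopfer and K.-T. Sturm. Semiclassical limit of Polyakov--Liouville measure and Q-curvature uniformization on even-dimensional manifolds. arXiv:2606.14443.

\bibitem{GZ} V.~Guedj and A.~Zeriahi. \emph{Degenerate complex Monge--Amp\`ere equations}. EMS Tracts in Mathematics 26, 2017.

\bibitem{Hiep} P.~H. Hiep. H\"older continuity of solutions to the Monge--Amp\`ere equations on compact K\"ahler manifolds. \emph{Ann. Inst. Fourier} 60, 2010.

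\bibitem{Hor} L.~H\"ormander. The spectral function of an elliptic operator. \emph{Acta Math.} 121, 1968.

\bibitem{Kah} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9, 1985.

\bibitem{KT} A.~N. Kolmogorov and V.~M. Tikhomirov. $\ep$-entropy and $\ep$-capacity of sets in function spaces. \emph{Uspekhi Mat. Nauk} 14, 1959.

\bibitem{LRV} H.~Lacoin, R.~Rhodes and V.~Vargas. Path integral for quantum Mabuchi K-energy. \emph{Duke Math. J.} 171, 2022.

\bibitem{RV} R.~Robert and V.~Vargas. Gaussian multiplicative chaos revisited. \emph{Ann. Probab.} 38, 2010.

\bibitem{Yau} S.-T. Yau. On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I. \emph{Comm. Pure Appl. Math.} 31, 1978.

\end{thebibliography}

\end{document}
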